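\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{The Integral Bernstein Center of Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum of the $\ell$-adic integral Bernstein center of a $p$-adic symplectic, odd special orthogonal or unitary group, up to universal homeomorphism, in terms of enhanced Langlands parameters. The result covers all representations, generic or not, in every depth and for every $p$, provided that $\ell\neq p$ exceeds the dimension of the natural representation by at least two. We deduce a classification of the $\ell$-blocks. When the cardinality of the residue field has odd order modulo $\ell$ we determine the center exactly.
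\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of order $q$, and let $\ell\neq p$ be a prime. A family of smooth representations of a $p$-adic group that satisfies Schur's lemma maps its base to the spectrum of the integral Bernstein center. This spectrum therefore controls congruences between representations. For $\GL_n$ it is well understood. Vign\'eras \cite{Vi1} and Helm \cite{He} found the blocks, and Helm and Moss \cite{HM} used gamma factors in families to identify the center with the ring of functions on the moduli of Langlands parameters. With a similar result for classical groups in view, Girsch \cite{Gi} constructed doubling gamma factors in families, which have the merit of applying to representations without a Whittaker model.

There has since been much progress on the part of the center that is visible through semisimple parameters. Dat, Helm, Kurinczuk and Moss \cite{DHKM2} formulated local Langlands in families, which describes this part, and proved it for classical groups at banal primes. Girsch and Kurinczuk \cite{GK} interpolated the transfer of generic representations to general linear groups. Fargues and Scholze \cite{FS} constructed a map from functions on parameters to the integral center, which is known to be compatible with the classical correspondence in many cases (see \cite{DHKZ}). The whole center is larger, since it separates the supercuspidal members of an $L$-packet, and we know of no conjectural description of it at nonbanal primes. Concerning its idempotents, Lanard \cite{La} found the unipotent $\ell$-blocks of simply connected groups. For odd $p$, Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} identified the $\ell$-blocks of classical groups with the components of a graph defined by types, and Dat and Fintzen \cite{DF} gave a reduction to depth zero in the tame case. In this article we describe the spectrum of the whole center in terms of Langlands parameters.

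We need some notation. Let $G$ be $\operatorname{Sp}(V)$, $\operatorname{SO}(V)$ with $\dim V$ odd, or $\operatorname U(V)$; it need not be quasi-split. Here $V$ has dimension $n$ over $E$, where $E=F$ in the first two cases and $E/F$ is quadratic in the third. Parameters for $G$ are conjugate self-dual of dimension $N$ and sign $b$, where $(N,b)$ equals $(n+1,1)$, $(n-1,-1)$ and $(n,(-1)^{n-1})$ respectively. \emph{Throughout we assume that $\ell>n+1$.} We write $\OO=\overline{\mathbb Z}_\ell$, identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, and let $\ZZ(G)$ be the center of the category of smooth $\OO[G]$-modules. Two integral irreducible representations are \emph{linked} if $\ZZ(G)$ acts on them by characters that are congruent modulo the maximal ideal of $\OO$. The generic fibre of $\operatorname{Spec}\ZZ(G)$ is the Bernstein variety, and the linkage classes are the closed points of the special fibre, depth by depth.

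The supercuspidal support of an irreducible representation $\pi$ consists of a general linear part, with parameter $\beta$, and a supercuspidal representation of a smaller classical group. We call the enhanced parameter $(\phi,\eta)$ of the latter the \emph{core} of $\pi$. Thus $\phi$ is a sum of distinct summands $\rho\boxtimes S_a$, and $\eta$ attaches a sign to each of them. Let $\lambda(\pi)$ be the semisimple parameter of $\pi$, an $N$-dimensional representation of the Weil group $W_E$. For integral $\pi$ let $\bar\lambda(\pi)$ be its semisimplified reduction.

An irreducible representation of $W_E$ is \emph{singular} if $\ell$ divides the order of the image of inertia. A \emph{cycle} is the semisimplified reduction of a singular irreducible representation of sign $b$ and dimension at most $N$. It is the sum of one orbit under twisting by $\nu=|\cdot|_E$. A summand $\rho\boxtimes S_a$ \emph{lies on} a cycle $\delta$ if all constituents of its reduction occur in $\delta$. Two cores \emph{agree modulo} a set $\Delta$ of cycles if
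\begin{itemize}
\item they have the same summands, with the same signs, off the cycles in $\Delta$, and
\item for each $\delta\in\Delta$, the product of the signs of the summands lying on $\delta$ is the same for both.
\end{itemize}

\begin{theorem}[Linkage]\label{main}
Two integral irreducible representations $\pi,\pi'$ of $G$ are linked if and only if $\bar\lambda(\pi)=\bar\lambda(\pi')$ and their cores agree modulo the cycles contained in $\bar\lambda(\pi)$.

Consequently, let $z$ be a regular function on the Bernstein variety, of bounded depth, which is integral at integral points. Then $z^{\ell^k}\in\ZZ(G)$ for large $k$ if and only if $z(\pi)\equiv z(\pi')$ for all such pairs.
\end{theorem}

For example, let $G=\operatorname{Sp}_4(F)$ and let $\omega$ be the unramified quadratic character. The packet of $1\oplus\omega\oplus(\omega\boxtimes S_3)$ has two supercuspidal members. If $\ell\mid q^2+1$, then $1+\nu+\nu^2+\nu^3$ is a cycle and both are linked to the Steinberg representation. If $\ell\mid q-1$, they are linked neither to each other nor to the rest of their packet. Gamma factors depend only on $\lambda(\pi)$, so they never separate the members of this packet.

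We say that a cycle is \emph{attained} on a Bernstein component if it is contained in $\bar\lambda(\pi)$ for some integral $\pi$ in that component.

\begin{theorem}[Blocks]\label{blocks}
Two integral irreducible representations $\pi,\pi'$ lie in the same block of the category of smooth $\OO[G]$-modules if and only if the following hold.
\begin{enumerate}
\item The restrictions of $\bar\lambda(\pi)$ and $\bar\lambda(\pi')$ to inertia agree, and each conjugate self-dual irreducible representation occurs in $\bar\lambda(\pi)$ and $\bar\lambda(\pi')$ with multiplicities of the same parity.
\item The same cycles are attained on the components of $\pi$ and $\pi'$, and the cores agree modulo these cycles.
\end{enumerate}
\end{theorem}

\begin{theorem}[Linear primes]\label{linear}
Suppose that $q$ has odd order modulo $\ell$. Then $\ZZ(G)=\prod_c\ZZ_{k(c)}$. Here $c$ runs over the cores of $G$, we put $k(c)=(N-\dim c)/2$, and $\ZZ_k$ is the ring of those functions on the moduli over $\OO$ of parameters for $\GL_k(E)$ whose value at a semisimple $\beta$ in characteristic zero depends only on the sum of $\beta$ and its conjugate dual.
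\end{theorem}

The proofs use no types for $G$, which is why $p=2$ is allowed. We study the operator $P$ that restricts an elliptic character to the elements of pro-order prime to $\ell$. In analogy with theorems of Brauer and Osima on finite groups (see \cite{Na}), we show that $P$ controls linkage. Endoscopy expresses $P$ through twisted general linear groups, whose modular representations are known, and shows that it is a tensor product over the cycles. A combinatorial argument then treats a single cycle. Reducing an elliptic character identity by means of Brauer characters is an idea of Dat and Vign\'eras \cite{Da}. Our answer is modelled on the blocks of finite classical groups found by Fong and Srinivasan \cite{FoS}, with cycles in the role of cohooks, and Proposition \ref{tensor} is modelled on the basic sets of Geck and Hiss \cite{GH}. We use the endoscopic classification and inherit its hypotheses; see \cite{AGIKMS} for the role of the twisted weighted fundamental lemma.

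Sections \ref{prelim} and \ref{classical} collect the results that we quote and describe cycles. Section \ref{elliptic} relates $P$ to the center, and Section \ref{stable} analyses $P$ on stable characters. The two implications of Theorem \ref{main} are proved in Sections \ref{necessity} and \ref{sufficiency}, and the other two theorems in Section \ref{last}. We do not treat even orthogonal groups or primes $\ell\le n+1$. When cycles exist, we determine the ring $\ZZ(G)$ only up to $\ell$-th powers, as in Theorem \ref{main}.

\section{Notation and Preliminaries}\label{prelim}

A bar denotes semisimplified reduction and a star denotes the conjugate dual. Haar measures give open pro-$p$ subgroups a volume in $p^{\mathbb Z/2}$. All parameters have dimension at most $N$. Note that $\ell$ is odd and $N<\ell-1$.

\subsection{The center}
Let $H$ be a connected reductive $p$-adic group and $\ZZ_{\mathbb C}(H)$ its complex Bernstein center. An element of $\ZZ_{\mathbb C}(H)$ is \emph{integral} if it lies in $\ZZ(H)$, that is, if it preserves $C_c^\infty(H,\OO)$. It is \emph{weakly integral} if it takes values in $\OO$ on integral irreducible representations. For a Levi subgroup $M$ let $z\mapsto z_M$ be pullback along parabolic induction.

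We use the following results of \cite{DHKM1} and \cite{DHKM2}. Second adjointness holds integrally. The factor of $\ZZ(H)$ of bounded depth is the base change of a flat finitely generated $\mathbb Z_\ell$-algebra, and inverting $\ell$ gives the corresponding factor of $\ZZ_{\mathbb C}(H)$. The map $z\mapsto z_M$ sends $\ZZ(H)$ to $\ZZ(M)$ and is finite in bounded depth. An irreducible representation is integral if and only if its supercuspidal support is.

In particular parabolic induction preserves linkage. For a product of groups, linkage can be tested factor by factor. Indeed, external products of integral elements are integral, and evaluating an integral element on a lattice in a representation of one factor gives an integral element for the other.

\begin{lemma}\label{frob}
Let $z$ be weakly integral of bounded depth, with congruent values on linked representations. Then $z^{\ell^k}$ is integral for large $k$.
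\end{lemma}
\begin{proof}
On each torus of unramified twists, $z$ is a Laurent polynomial with integral values and hence with integral coefficients. By the finiteness above, $z$ is an integral element over a model $A$ of the center over a finite extension of $\mathbb Z_\ell$, with uniformizer $\varpi$. The ring $B=A[z]$ is flat, and $\varpi^jB\subseteq A$ for some $j$. Every $\Fl$-point of $B$ lifts to an $\OO$-point, which comes from an integral representation. By hypothesis the finite map $\operatorname{Spec}B/\varpi\to\operatorname{Spec}A/\varpi$ is therefore injective on $\Fl$-points. So $z^{\ell^i}\in A+\varpi B$ for some $i$ (see \cite[\S6]{Ko}), and then $z^{\ell^{i+j}}\in A$.
\end{proof}

This lemma deduces the second part of Theorem \ref{main} from the first.

\subsection{General linear groups}
We identify supercuspidal supports for $\GL_k(E)$ with semisimple representations of $W_E$, over $\mathbb C$ and over $\Fl$. This is compatible with reduction \cite{Vi2}. The following facts are in \cite{He}, \cite{Vi1} and \cite{MS}.
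\begin{enumerate}
\item[(G1)] The integral center acts on two irreducible $\Fl$-representations by the same character if and only if they have the same supercuspidal support.
\item[(G2)] The irreducible $\Fl$-representations $Z(\mathfrak m)$ are classified by multisegments of supercuspidal representations. If $\widetilde{\mathfrak m}$ lifts $\mathfrak m$ segment by segment, the reduction of $Z(\widetilde{\mathfrak m})$ contains $Z(\mathfrak m)$ once, and its other constituents are smaller for a fixed partial order.
\item[(G3)] A product of two irreducible $\Fl$-representations is irreducible if their supercuspidal supports meet no common $\nu$-orbit, or if they are cuspidal of different sizes. An integral supercuspidal representation has irreducible reduction. Each supercuspidal support belongs to a unique generic irreducible representation.
\end{enumerate}

\begin{lemma}\label{samecore}
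Integral irreducible representations of $G$ with the same core and the same $\bar\lambda$ are linked.
\end{lemma}
\begin{proof}
Their general linear parts satisfy $\bar\beta+\bar\beta^*=\bar\beta'+\bar\beta'^*$. Choose lifts $r_j$ of the constituents of $\bar\beta$. By (G1) we may replace $\beta$ by $\bigoplus r_j$, and $\beta'$ by the same sum with some $r_j$ changed to $r_j^*$. These give the same supercuspidal support for $G$.
\end{proof}

\subsection{Cycles}
By a \emph{summand} we mean an irreducible representation $\rho\boxtimes S_a$ of $W_E\times\operatorname{SL}_2$ of sign $b$. Its semisimple parameter is $\rho\nu^{(1-a)/2}\oplus\dots\oplus\rho\nu^{(a-1)/2}$. A \emph{discrete parameter} is a sum $\phi$ of distinct summands, and we allow the zero parameter $\emptyset$. We write $\bar\phi$ for the reduction of its semisimple parameter. We call $\phi$ \emph{singular} if one of the $\rho$ is singular, and \emph{regular} otherwise.

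\begin{lemma}\label{cycles}
The reduction of a singular summand is a multiple of a cycle. If a cycle exists, then $q$ has even order modulo $\ell$. A cycle $\delta$ is the sum of a $\nu$-orbit, say of size $e$, and there are regular conjugate self-dual irreducible representations $\rho_1,\rho_2$ with the following properties.
\begin{enumerate}
\item Their reductions are irreducible, $\bar\rho_2=\nu^{e/2}\bar\rho_1$, and their signs differ by $(-1)^e$.
\item The representation $[a]_i=\rho_i\boxtimes S_a$ lies on $\delta$ if and only if it has sign $b$.
\item A summand whose reduction contains an unramified twist of $\bar\rho_1$ lies on $\delta$. If it is regular, it is one of the $[a]_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widetilde\rho$ be integral, irreducible and singular. By It\^o's theorem \cite[Chapter 14]{Is}, a finite solvable linear group of degree less than $\ell-1$ has a normal Sylow $\ell$-subgroup. Hence the restriction of $\widetilde\rho$ to inertia contains $\tau\otimes\zeta$, where $\tau$ is irreducible with image of order prime to $\ell$ and $\zeta\ne1$ is a character of $\ell$-power order. Let $f$ be the index in $W_E$ of the stabilizer of $\tau$, put $Q=q_E^f$, and let $e$ be the order of $Q$ modulo $\ell$. The stabilizer of $\tau\otimes\zeta$ has index $fe$ times a power of $\ell$, and this power is $1$ because $N<\ell$. The irreducible representations containing $\tau$ are unramified twists of each other, with coordinate $t=\chi(\mathrm{Fr})^f$ for the twist by $\chi$. The integral ones have irreducible reduction. By Clifford theory, $\widetilde\rho$ reduces to the sum of a $\nu$-orbit of these reductions, of size $e$.

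Now let $\widetilde\rho$ be conjugate self-dual. Duality then inverts $t$, for a suitable base point, so two representations $\rho_1,\rho_2$ containing $\tau$ are conjugate self-dual, with $t=\pm1$. Likewise $\widetilde\rho$ has one other conjugate self-dual unramified twist $\widetilde\rho'$, given by $\chi(\mathrm{Fr})^{fe}=-1$.

Choose $w\in W_F$, nontrivial on $E$ if $E\ne F$, that conjugates $\tau\otimes\zeta$ to its dual. The element $w^2\in W_E$ has degree $fek$ for some $k$. Then $w$ acts on tame inertia by $Q^{\pm ek/2}$, which is an integral power of $q$. As $w$ inverts $\zeta$, this number is $-1$ modulo $\ell$. Hence $q$ has even order, $k$ is odd and $Q^{e/2}\equiv-1$. In particular $\bar\rho_2=\nu^{e/2}\bar\rho_1$.

The sign $s$ of a representation is defined by a form with $B(gx,wgw^{-1}y)=B(x,y)$ and $B(y,x)=sB(x,w^2y)$. On the $\tau$-isotypic, respectively $(\tau\otimes\zeta)$-isotypic, subspace this form is nonzero and is determined up to a scalar by the action of inertia. So an unramified twist $\chi$ that preserves conjugate self-duality changes the sign by $\chi(w^2)$. This proves (1), and shows that $\widetilde\rho$ and $\widetilde\rho'$ have opposite signs.

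Among the twists of $\bar\rho_i$ there are two self-dual $\nu$-orbits, given by $t^e=\pm1$. One contains $\bar\rho_i$ and the other contains $\nu^{1/2}\bar\rho_i$. They are the reductions of $\widetilde\rho$ and $\widetilde\rho'$, in some order. A conjugate self-dual constituent that occurs once in a reduction inherits the sign, as one sees on a lattice $L$ with $\varpi L^\vee\subseteq L\subseteq L^\vee$. So the cycle is the first orbit if $\rho_i$ has sign $b$ and the second otherwise. This gives (2). It also shows that $\widetilde\rho\boxtimes S_a$, when it has sign $b$, reduces to $a$ times this cycle. Since the cycle is determined by $\tau$, we obtain (3).
\end{proof}

The integers $a$ for which $[a]_i$ has sign $b$ have a fixed parity, and we call the index $i$ \emph{odd} or \emph{even} accordingly. For even $i$ we put $[0]_i=\emptyset$. One can picture $\delta$ as a circle with $e$ vertices, and the reduction of $[a]_i$ as the arc of $a$ vertices centered at $\bar\rho_i$, which may wrap around. The self-dual vertices are the $\bar\rho_i$ with $i$ odd. The discrete parameters with reduction $\delta$ are the singular irreducible ones and the parameters
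\[\psi_a=[a]_1\oplus[e-a]_2,\qquad 0\le a\le e,\]
with $a$ of the right parity. If the index $2$ is odd, then $[e+1]_1$ has reduction $\delta+\bar\rho_2$.

\section{Classical Groups}\label{classical}

\subsection{Elliptic characters}
Let $H$ be a connected classical group with compact center; here we allow even orthogonal groups. Let $\Ell(H)$ be the span of the irreducible characters $\Theta_\pi$ on the regular elliptic set, with the elliptic inner product. A function is \emph{cuspidal} if its regular nonelliptic orbital integrals vanish, or equivalently if its trace vanishes on properly induced representations \cite{Ka}.

Schneider and Stuhler \cite{SS} attach to $\pi$ a cuspidal function $f_\pi$. Its orbital integral at a regular elliptic $g$ is $\Theta_\pi(g^{-1})$, and $\tr\pi'(f_\pi)=\langle\Theta_\pi,\Theta_{\pi'}\rangle$. It is an alternating sum of functions $\chi/\vol(J)$, with $\chi$ a character of a compact open subgroup $J$. By linearity, $\Theta\mapsto f_\Theta$ identifies $\Ell(H)$ with the cuspidal functions modulo those of trace zero. Put $d(\Theta)=f_\Theta(1)$. For a discrete series $\pi$, the number $d(\Theta_\pi)$ is the formal degree.

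Let $H_{\ell'}$ be the set of elements that topologically generate a compact group of pro-order prime to $\ell$. Equivalently, each eigenvalue is a unit whose residue has order prime to $\ell$. This set is open, closed and stably invariant. Multiplication by its characteristic function $1_{\ell'}$ preserves cuspidal functions, and so defines an orthogonal projection $P$ of $\Ell(H)$. We have
\begin{equation}\label{dP}
d(P\Theta)=d(\Theta).
\end{equation}

\subsection{The endoscopic classification}
We use the following results. For (E1) and (E3)--(E5) see \cite{Ar1}, \cite[\S\S2.1, 2.2, 6.5]{Ar2}, \cite{Mok}, \cite{KMSW}, \cite{Ish} and \cite[I.4]{MW}. For (E2) see \cite{Mo} and \cite{AMS}.

(E1) The elliptic tempered representations of $G$ are the $\pi(\phi,\eta)$, where $\phi$ is a sum of two discrete parameters, of total dimension $N$, with trivial determinant if $G$ is symplectic. Here $\eta$ attaches a sign to each distinct summand. The product of the signs of the summands of multiplicity one is a sign $\epsilon(G)$ that depends only on the Witt tower. Up to sign, the elliptic character depends only on $\phi$ and on the signs of the summands of multiplicity one. The characters so obtained form an orthonormal basis of $\Ell(G)$.

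(E2) The representation $\pi(\phi,\eta)$ has the same semisimple parameter as $\phi$. To find its core, first delete both copies of each repeated summand. Then perform the following operations for each $\rho$ as long as possible: delete two consecutive summands of the same sign; replace $\rho\boxtimes S_a$ by $\rho\boxtimes S_{a-2}$ if $a>2$ and the latter is absent; delete $\rho\boxtimes S_2$ if its sign is $+$. The pairs that admit no such operation are exactly the parameters of supercuspidal representations.

(E3) The \emph{type} of a discrete parameter $\phi$ is its dimension together with, if $E=F$, its determinant. It determines a quasi-split classical group $H$, a twisted endoscopic group of $\GL_{\dim\phi}(E)$, whose natural representation has dimension at most $n$. Let $S_\phi\in\Ell(H)$ be the stable character of the packet of $\phi$. Put $\|\phi\|^2=2^j$, where $j$ is the number of summands, and declare distinct parameters orthogonal. For a fixed type, $\phi\mapsto S_\phi$ is a multiple of an isometry onto the stable functions in $\Ell(H)$. If $H$ is even orthogonal, we average over the outer automorphism and consider only invariant functions. If $H$ is unitary, we choose the auxiliary character of $E^\times$ to have $2$-power order.

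(E4) Let $\phi=\phi_1\oplus\phi_2$ be as in (E1). Up to a constant and a twist by a character, both depending only on the two types, the endoscopic transfer of $S_{\phi_1}\otimes S_{\phi_2}$ to $G$ is
\[\sum_\eta\eta(\phi_2)\Theta_{\pi(\phi,\eta)},\]
where $\eta(\phi_2)$ is the product of the signs of the summands of $\phi_2$.

(E5) Let $\theta$ be the pinned automorphism of $\GL_k(E)$ that realizes conjugate duality. For a conjugate self-dual parameter $\phi$ let $\Pi_\phi$ be the standard module, extended to $\GL_k(E)\rtimes\langle\theta\rangle$ so that $\theta$ fixes the Whittaker functional. If $\phi$ is discrete, its twisted character is the transfer of $S_\phi$. The stable orbital integrals of any cuspidal function on $H$ (outer invariant, as in (E3)) are those of the transfer of a twisted cuspidal function.

(E6) Up to sign and powers of $2$ and $\sqrt p$, we have $d(S_\phi)=L(1,\Ad\phi)/L(0,\Ad\phi)$ \cite{ILM,BP1,BP2}. Here $\Ad$ is a symmetric square, exterior square or Asai representation. An irreducible $\rho$ has sign $-b$ exactly when $\Ad\rho$ has a nonzero fixed vector.

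(E7) Semisimple parameters are equivariant for automorphisms of $\mathbb C$ fixing $\sqrt p$ \cite{DHKM2}. This also holds for even orthogonal groups, because the parameter of a supercuspidal representation is determined by its reducibility points \cite{Mo}.

\section{Elliptic Characters and the Center}\label{elliptic}

The center acts on $\Ell(G)$ by $z\Theta_\pi=z(\pi)\Theta_\pi$. By (E2), elliptic tempered representations are integral. For a set $X$ of supercuspidal supports we write $1_X$ for the corresponding orthogonal projection of $\Ell(G)$.

\begin{proposition}\label{orth}
For every linkage class $X$, the projection $1_X$ commutes with $P$.
\end{proposition}
\begin{proof}
Let $f\in C_c^\infty(G,\OO)$, let $g\notin G_{\ell'}$ be regular elliptic, and let $m=\ell^k$. We claim that the convolution power $f^{*m}$ satisfies
\begin{equation}\label{power}
\int_Gf^{*m}(x^{-1}gx)\,dx\in m\OO.
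\end{equation}
Choose an open pro-$p$ subgroup $K$ under which $f$ is bi-invariant, and give it volume $1$. The integral is the sum of $\prod_{i=0}^{m-1}f(x_i^{-1}x_{i+1})$ over the sequences $(x_i)_{i\in\mathbb Z}$ in $G/K$ with $x_{i+m}=gx_i$. Only finitely many terms are nonzero since $g$ is regular elliptic. The shift permutes the sequences and preserves the terms, and its $m$-th power is $g$. Every orbit of $g$ on $G/K$ has length divisible by $\ell$. So every orbit of the shift has length divisible by $m$, which proves the claim.

Now suppose that $P\Theta=\Theta$. The function $f_\Theta1_{\ell'}$ is a sum of class functions on finite groups $J/U$, with $U$ pro-$p$, that are supported on elements of order prime to $\ell$. Such class functions are combinations of projective characters. Hence $f_\Theta$ has the same traces as some $\sum c_i\varepsilon_i$, with $c_i\in\mathbb C$ and idempotents $\varepsilon_i\in C_c^\infty(G,\OO)$.

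Choose $z\in\ZZ(G)$ congruent to $1$ on $X$ and to $0$ on the finitely many other classes that occur in $\Theta$. Then $z^m\Theta$ corresponds to $\sum c_i(z\varepsilon_i)^{*m}$ and converges $\ell$-adically to $1_X\Theta$ as $k\to\infty$. By \eqref{power} the limit vanishes outside $G_{\ell'}$. So the self-adjoint operator $1_X$ preserves the image of $P$.
\end{proof}

\begin{proposition}\label{integral}
Let $\Theta\in\Ell(H)$ be an $\OO$-linear combination of irreducible characters with $P\Theta=\Theta$. Then $d(\Theta)\in\OO$.
\end{proposition}
\begin{proof}
Equip the Lie algebra with the trace form over $\mathbb Q_p$. For $u\in H$ of $\ell$-power order, including $u=1$, give its centralizer the measure that corresponds under $\exp$ to the self-dual measure. Let $O_u$ be the resulting orbital integral. If $L\subseteq L^\perp$ is a small $u$-stable lattice and $A=L^\perp/L$, then $\exp(L^u)$ has volume $|A^u|^{-1/2}$. Since $|A^u|\equiv|A|$ modulo $\ell$, there is a sign $s(u)$ with
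\[\vartheta(u):=s(u)|A^u|^{1/2}\equiv|A|^{1/2}.\]
Shrinking $L$ multiplies $|A|/|A^u|$ by the square of an integer congruent to $1$. So $s(u)$ depends only on the conjugacy class of $u$. Put $D=\sum_us(u)O_u$, summed over conjugacy classes.

Let $\chi$ be a character of a compact open subgroup $J$. Choose $L$ stable under $J$, with $\chi$ factoring through $\Gamma=J/\exp L$. As $\exp L$ is pro-$p$, the classes of $\ell$-elements in $J$ and in $\Gamma$ correspond, and centralizers map onto centralizers. Hence
\[D(\chi/\vol J)=\frac1{|\Gamma|}\sum_u\chi(u)\vartheta(u),\]
where $u$ runs over the $\ell$-elements of $\Gamma$. On a Sylow $\ell$-subgroup, $\vartheta^2$ is a permutation character of degree prime to $\ell$. The $\OO$-span of the characters of an $\ell$-group is a henselian local ring, so it contains $\vartheta$. By Brauer's characterization of characters, $\vartheta$ extended by zero lies in the $\OO$-span of the characters of $\Gamma$. The displayed sum is therefore in $\OO$, and so is $D(f_\Theta)$.

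All regular orbital integrals of $f_\Theta(1-1_{\ell'})$ vanish. By the density theorem \cite{HC} we get $O_u(f_\Theta)=0$ for $u\ne1$. Thus $D(f_\Theta)=d(\Theta)$.
\end{proof}

\begin{proposition}\label{criterion}
Let $z\in\ZZ_{\mathbb C}(G)$ be such that $z_M$ is integral for every proper Levi subgroup $M$. Suppose that $d(z\Theta)\in\OO$ whenever $\Theta$ corresponds to an $\OO$-valued cuspidal function. Then $z$ is integral.
\end{proposition}
\begin{proof}
Call a linear form on the Grothendieck group \emph{integral} if it is $\pi\mapsto\tr\pi(f)$ for an $\OO$-valued $f$. The form determines $f(1)$ by the Plancherel formula. As $z$ commutes with translations, it suffices to show that $(zf)(1)\in\OO$ for all such $f$.

Composition with parabolic induction $i_M$ preserves integral forms. Indeed, the trace on an induced representation is a finite sum of traces of constant terms, indexed by the orbits of a small pro-$p$ subgroup on the flag variety. Composition with the Jacquet functor $r_M$ preserves them too. Indeed, by second adjointness the functor $\pi\mapsto(r_M\pi)^K$, for $K\subseteq M$ open pro-$p$, is represented by a finitely generated projective $\OO[G]$-module.

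By \cite[\S5]{BDK}, a suitable product $\mathsf A$ of operators $1-w_M^{-1}i_Mr_M$, with $M$ proper, kills all properly induced representations. The integers $w_M$ divide the order of the relative Weyl group, so they are prime to $\ell$. Any integral form $\Phi$ can thus be written as
\[\Phi=\Phi\circ\mathsf A+\sum_{M\neq G}\Phi_M\circ r_M,\]
where $\Phi\circ\mathsf A$ is integral and cuspidal and the $\Phi_M$ are integral. The hypothesis on $d$ handles the first term. The element $z$ carries the other terms to the integral forms $(z_M\Phi_M)\circ r_M$.
\end{proof}

\section{Stable Characters}\label{stable}

Let $\FF$ be the inner product space with basis the discrete parameters, as in (E3). Since $P$ preserves stable functions, it defines an orthogonal projection of $\FF$ that preserves types. By \eqref{dP} and the positivity of formal degrees,
\begin{equation}\label{nonzero}
P\phi\ne0\quad\text{for every discrete parameter }\phi.
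\end{equation}
Let $\FF_\delta$ be spanned by the parameters lying on $\delta$, and $\FF_0$ by those with no summand on any cycle. Direct sum identifies $\FF$ isometrically with the part of $\FF_0\otimes\bigotimes_\delta\FF_\delta$ of dimension at most $N$.

By the \emph{twisted Grothendieck group} we mean that of the finite length representations of $\GL_k(E)\rtimes\langle\theta\rangle$, modulo those induced from $\GL_k(E)$. It is free on the $\theta$-stable irreducible representations, each with a chosen extension.

\begin{lemma}\label{relations}
Let $\phi$ be a discrete parameter lying on $\delta$. There are integers $u_\psi$, indexed by the regular discrete $\psi$ with $\bar\psi=\bar\phi$, such that
\[P(\phi\oplus\phi')=\sum_\psi u_\psi P(\psi\oplus\phi')\]
for every discrete $\phi'$ with no summand on $\delta$. They can be chosen to depend only on the reduction of $\Pi_\phi$.
\end{lemma}
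\begin{proof}
A self-dual segment on $\delta$ is centered at $\bar\rho_1$ or $\bar\rho_2$. So every self-dual multisegment on $\delta$ has a self-dual lift supported on $\rho_1\nu^{\mathbb Z/2}\cup\rho_2\nu^{\mathbb Z/2}$. By (G2), the reductions of the corresponding irreducible representations span the part of the twisted Grothendieck group over $\Fl$ that is supported on $\delta$. Expanding these lifts in standard modules gives a relation
\begin{equation}\label{rel}
\overline{\Pi}_\phi=\sum_\psi u_\psi\overline{\Pi}_\psi.
\end{equation}
By Lemma \ref{cycles}, each $\psi$ here is either discrete and regular, or such that $\Pi_\psi$ is induced from a proper $\theta$-stable parabolic subgroup.

We show that \eqref{rel} persists when $\phi'$ is added to every parameter. Let $M=\GL_{\dim\phi}\times\GL_{\dim\phi'}$, with opposite parabolic subgroups $R$ and $\overline R$. We work over a discrete valuation ring with residue field $\Fl$. Consider admissible $M$-modules $\Sigma$ whose simple subquotients have supercuspidal support $(\bar\phi,\bar\phi')$. By the geometric lemma and (G1), $\Sigma$ is functorially a direct summand of $r_Ri_{\overline R}\Sigma$. This yields a natural map $i_{\overline R}\Sigma\to i_R\Sigma$. It is an isomorphism for simple $\Sigma$ by (G3), and hence for lattices and their reductions. Up to an inner automorphism, $\theta$ acts on $M$ by $\theta\times\theta$ and exchanges $R$ and $\overline R$. So an action of $\theta\times\theta$ on $\Sigma$ functorially gives an automorphism $T_\Sigma$ of $i_R\Sigma$ that intertwines $\theta$.

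Let $\Sigma$ be a stable lattice in $\Pi_\psi\otimes\Pi_{\phi'}$, where $\psi$ is any of the parameters in \eqref{rel}, including $\phi$. Then $i_R\Sigma$ is a lattice in the standard module $\Pi_{\psi\oplus\phi'}$, so $T_\Sigma$ is a unit $\kappa_\psi$ times the normalized action of $\theta$. The residue of $\kappa_\psi$ can be read off on the generic constituent of the reduction of $\Sigma$. That constituent occurs once and, with its normalized action, does not depend on $\psi$. Hence neither does the residue $\bar\kappa$. Applying the additive map $\Sigma\mapsto(i_R\Sigma,\bar\kappa^{-1}T_\Sigma)$, we obtain
\[\overline\Pi_{\phi\oplus\phi'}=\sum_\psi u_\psi\overline\Pi_{\psi\oplus\phi'}.\]

Let $x$ be a regular element of the twisted coset such that $x^2$ is compact of pro-order prime to $\ell$. A twisted character at $x$ is the trace of $x$ on the fixed vectors of a small pro-$p$ group normalized by $x$. There $x$ has order prime to $\ell$, so the trace depends only on the reduction. The last relation therefore holds for twisted characters at all such $x$. These characters are locally integrable \cite{Cl}, so it holds on $f1_{\ell'}$ for every twisted cuspidal $f$, and there the induced terms vanish. Up to sign and eigenvalues $\pm1$, the element $x^2$ has the same eigenvalues as a norm of $x$. Hence transfer commutes with multiplication by $1_{\ell'}$. The remaining parameters have the same reduction and so the same type, and (E5) completes the proof.
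\end{proof}

\begin{proposition}\label{tensor}
The vectors $P\psi$, for regular $\psi$, form a basis of $P\FF$. The projection $P$ preserves the grading by reductions and each $\FF_\delta$, and $P=1\otimes\bigotimes_\delta P|_{\FF_\delta}$.
\end{proposition}
\begin{proof}
The $P\psi$ span by Lemma \ref{relations}. To prove independence, fix a type, with group $H$. By \cite{SS} and \cite{MeS}, the representations generated by the fixed vectors of the congruence subgroups $U^{(r)}_x$ form a direct factor with finitely many Bernstein components. For such $\pi$, the function $f_\pi$ can be built from class functions on the quotients of facet stabilizers by the corresponding groups $U^{(r)}$. Let $\FF^r$ be spanned by the parameters whose packets lie in this factor. It is finite dimensional, and it is the space of stable elliptic functions of the factor.

Write a compact element as $g=su$, with $s\in H_{\ell'}$ commuting with $u$ of $\ell$-power order. For a polynomial $h$ let $1_h$ be the characteristic function of the set where $u$ has characteristic polynomial $h$. It is stably invariant, and on a facet stabilizer it factors through the above quotient. So the $1_h$ are orthogonal projections of $\FF^r$ with sum $1$, and one of them is $P$. In particular the orthogonal projection onto $\FF^r$ commutes with $P$. Hence the $P\psi$ with regular $\psi\in\FF^r$ span $P\FF^r$.

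Let $c$ be a primitive root modulo $\ell$ and put $(\Psi\Theta)(su)=\Theta(su^c)$. Choose an automorphism $\gamma$ of $\overline{\mathbb Q}_\ell$ over $\mathbb Q_\ell^{\mathrm{ur}}$ that raises roots of unity of $\ell$-power order to the power $c$. Then $\Psi\Theta_\pi=\Theta_{\gamma\pi}$, and $\Psi$ preserves stability. A discrete parameter is determined by its semisimple parameter, so (E7) shows that $\Psi\phi$ is a multiple of $\gamma\phi$. If $\gamma\phi=\phi$, the multiple is $1$, by $P\Psi=P$ and \eqref{nonzero}. A regular conjugate self-dual $\rho$ is fixed by $\gamma$, since it is determined by its restriction to inertia and its reduction. So the trace of $\Psi$ on $\FF^r$ is at least the number of regular parameters in $\FF^r$.

On the other hand, $\Psi$ permutes the spaces $1_h\FF^r$. If $u\ne1$ and $u^c$ had the same characteristic polynomial, then $u$ would have at least $\ell-1>n$ eigenvalues. So the trace of $\Psi$ equals $\dim P\FF^r$. This proves independence.

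It follows that the relations of Lemma \ref{relations} span the kernel of $P$. The kernel is thus the sum over $\delta$ of graded subspaces of $\FF_\delta$, each tensored with all the other factors. The remaining assertions follow by taking orthogonal complements.
\end{proof}

\begin{lemma}\label{base}
Let $\mu=\delta$, or $\mu=\delta+\bar\rho_i$ with $i$ odd. Then $\langle P\psi,\psi'\rangle\ne0$ for all discrete $\psi,\psi'$ with reduction $\mu$.
\end{lemma}
\begin{proof}
If $e=1$ there is exactly one regular parameter with reduction $\mu$. So $P$ has rank one on this graded piece, and \eqref{nonzero} gives the claim.

Let $e\ge2$. The singular parameters $t_j$ with reduction $\mu$ are of the form $\widetilde\rho$, respectively $\rho_i\oplus\widetilde\rho$. By (G3) the $\Pi_{t_j}$ all have the same irreducible generic reduction. By Lemma \ref{relations} and Proposition \ref{tensor}, the kernel of $P$ on this piece is spanned by vectors $t_j-u$, with one combination $u$ of regular parameters.

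It suffices to show that $P\psi\ne\psi$ for each regular $\psi$. Indeed, every regular $\psi$ then occurs in $u$. By symmetry $\psi-P\psi$ is a nonzero multiple of $\sum_j(t_j-u)$, so $P\psi$ pairs nontrivially with every other basis vector. The remaining pairings are $\|P\psi\|^2$ and $\|Pt_j\|^2$, which are nonzero. By Proposition \ref{integral}, we only need to see that $d(S_\psi)\notin\OO$.

For any discrete $\psi$, (E6) gives $d(S_\psi)=\prod_\alpha(1-\alpha)/(1-\alpha q^{-1})$ up to a unit, with all factors nonzero. Here $\alpha=\xi q^{-j}$ runs over the Frobenius eigenvalues that define $L(s,\Ad\psi)$. The number $\xi$ is a root of unity of order dividing $4f$ for some $f\le N$. The numbers $j$ and $j+1$ are integers in $[0,N]$ or halves of such integers. As $N<\ell$, each factor is a unit or has the valuation $v_0$ of $q^{\ell-1}-1$. So $d(S_\psi)$ has valuation $-v_0\,o(\psi)$, where
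\[o(\psi)=\#\{\alpha\equiv q\}-\#\{\alpha\equiv1\}.\]
Telescoping along the $\operatorname{SL}_2$-strings and using self-duality, $o(\psi)$ is the multiplicity of $|\cdot|_F$ minus that of $1$ in the reduction of the inertia invariants of the semisimple parameter of $\Ad\psi$. A ramified irreducible representation contains these two characters equally often in its reduction. So $o(\psi)$ can be computed from $\Ad\bar\psi$, and it depends only on $\mu$.

We compute it for $t_j$. All the $\alpha$ are then nontrivial roots of unity of order prime to $\ell$, so none is congruent to $1$. Let $\chi$ be the Teichm\"uller lift of $\nu^{1/2}$. By the proof of Lemma \ref{cycles}, $\widetilde\rho\chi$ has sign $-b$. So $\Ad(\widetilde\rho\chi)$ has a fixed vector, and it is the twist of $\Ad\widetilde\rho$ by an unramified lift of $|\cdot|_F$. Hence some $\alpha$ is congruent to $q$, and $o(t_j)>0$.
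\end{proof}

\section{Separating Linkage Classes}\label{necessity}

Let $\phi$ be a sum of two discrete parameters, and let $\eta$ attach signs to its summands of multiplicity one. We give the repeated summands the sign $+$ and put
\[v(\phi,\eta)=\sum_{\phi=\phi_1\oplus\phi_2}\eta(\phi_2)\,\phi_1\otimes\phi_2,\]
with $\phi_1$ and $\phi_2$ discrete. These \emph{basic vectors} form an orthogonal basis of the part of $\FF\otimes\FF$ of total dimension at most $N$. Each has a parameter $\phi$, a reduction $\bar\phi$, and a core given by the rules of (E2). Its \emph{sign} is the product of the values of $\eta$. This is also the sign of its core, and it is its eigenvalue under the exchange of the two tensor factors.

We write $P$ also for $P\otimes P$, and we call basic vectors $v,v'$ \emph{adjacent} if $\langle Pv,v'\rangle\ne0$. Adjacent vectors have the same reduction and the same sign. By \eqref{nonzero}, a basic vector with discrete parameter is adjacent to itself. Every basic vector factors as $v=v_0\otimes\bigotimes_\delta v_\delta$. By Proposition \ref{tensor},
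\begin{equation}\label{factor}
v,v'\text{ are adjacent}\iff v_0=v_0'\text{ and }v_\delta,v'_\delta\text{ are adjacent for all }\delta.
\end{equation}

\begin{lemma}\label{dictionary}
Let $\pi,\pi'$ be elliptic tempered representations of $G$, with basic vectors $v,v'$. Then $\langle P\Theta_\pi,\Theta_{\pi'}\rangle\ne0$ if and only if $v$ and $v'$ are adjacent. In that case $\pi$ and $\pi'$ are linked.
\end{lemma}
\begin{proof}
Send $\phi_1\otimes\phi_2$ to the function in (E4). Corresponding elements of $G$ and of an endoscopic group have the same eigenvalues apart from $1$, so this linear map commutes with $P$. By Fourier inversion and (E1), it sends the basic vectors belonging to $G$ to nonzero multiples of the orthonormal basis of $\Ell(G)$. Their span is stable under $P$, which gives the first assertion. The second follows from Proposition \ref{orth}.
\end{proof}

Write $\pi\approx\pi'$ if the conditions of Theorem \ref{main} hold.

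\begin{proposition}\label{nec}
If $\pi$ and $\pi'$ are linked, then $\pi\approx\pi'$.
\end{proposition}
\begin{proof}
We use induction on $n$. Let $X$ be the $\approx$-class of $\pi$.

We first note that $1_X$ commutes with $P$. Let $v$ and $v'$ be adjacent. They have the same reduction, and $v_\delta,v'_\delta$ have the same sign for every $\delta$. If the reduction does not contain $\delta$, then the relevant graded pieces of $\FF_\delta$ contain no singular parameter. So $P$ is the identity on them and $v_\delta=v'_\delta$. The assertion now follows from \eqref{factor}, (E2) and Lemma \ref{dictionary}.

Next let $\Theta$ correspond to an $\OO$-valued cuspidal function $f$. Then $P\Theta$ corresponds to $f1_{\ell'}$, so its coefficients in the basis of (E1) lie in $\OO$. Proposition \ref{integral} applies to $1_XP\Theta=P1_X\Theta$. With \eqref{dP} we get
\begin{equation}\label{osima}
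d(1_X\Theta)\in\OO.
\end{equation}

From now on we work in the factor of depth at most $r$, where $r$ is the common depth of $\pi$ and $\pi'$. Let $Y$ be the finite set of supports of $\pi$, of $\pi'$ and of the elliptic tempered representations in this factor. We construct a weakly integral $z$ whose residue is constant on $\approx$-classes and equals $1_X$ on $Y$.

Let $\Delta$ be the set of cycles contained in $\bar\lambda(\pi)$. Only finitely many other cycles are attained in depth at most $r$, and each has a constituent that does not occur in $\bar\lambda(\pi)$. By the Jacobson density theorem there is $a\in\OO[W_E]$ acting as $1$ on $\bar\lambda(\pi)$ and as $0$ on those constituents. Let $z_1(\sigma)=\det\lambda(\sigma)(a)$ if the cores of $\sigma$ and $\pi$ agree modulo $\Delta$, and $z_1(\sigma)=0$ otherwise. The core is constant on Bernstein components, so $z_1$ is a weakly integral regular function. Wherever the determinant is a unit, all cycles contained in $\bar\lambda(\sigma)$ belong to $\Delta$. Hence the residue of $z_1$ is constant on $\approx$-classes. We obtain $z$ by multiplying $z_1$ by a polynomial in the functions $\tr\lambda(\sigma)(w)$ whose residue is $1$ at $\bar\lambda(\pi)$ and $0$ at the other reductions occurring in $Y$.

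By induction and (G1), linked representations of a proper Levi subgroup $M$ induce to $\approx$-equivalent supports. So $z_M^{\ell^k}$ is integral for large $k$, by Lemma \ref{frob}. Moreover $z^{\ell^k}$ converges to $1_X$ on $Y$. For large $k$ we therefore have $d(z^{\ell^k}\Theta)-d(1_X\Theta)\in\OO$ for all $\Theta$ as above, because their coefficients lie in $\OO$. By \eqref{osima} and Proposition \ref{criterion}, the element $z^{\ell^k}$ is integral. It is a unit at $\pi$, hence at $\pi'$, and so $\pi'\in X$.
\end{proof}

\section{Construction of Congruences}\label{sufficiency}

We fix a cycle $\delta$ and a singular irreducible $\widetilde\rho$ of sign $b$ with reduction $\delta$. Until the last proof of this section, all parameters lie on $\delta$. We first record three ways to find adjacent vectors.

\begin{lemma}\label{exchange}
Let $v$ be a basic vector with parameter $\phi$.
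\begin{enumerate}
\item If $\phi$ is discrete, then $v$ is adjacent to a vector with regular discrete parameter.
\end{enumerate}
Suppose now that $\phi=\phi_1\oplus\psi$, with $\phi_1,\psi$ discrete and $\mu=\bar\psi$ as in Lemma \ref{base}.
\begin{enumerate}
\setcounter{enumi}{1}
\item If this is the only such decomposition with second term of reduction $\mu$, then for every discrete $\psi'$ with reduction $\mu$, the vector $v$ is adjacent to one with parameter $\phi_1\oplus\psi'$.
\item If $\phi$ is regular, then the conclusion of (2) holds for some $\psi'\ne\psi$, whether or not the decomposition is unique.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we have $\langle Pv,\psi\otimes\emptyset\rangle=\langle P\phi,\psi\rangle$. This is nonzero for some regular $\psi$, by \eqref{nonzero} and Proposition \ref{tensor}. For (2),
\[\langle Pv,\phi_1\otimes\psi'\rangle=\pm\|P\phi_1\|^2\langle P\psi,\psi'\rangle\ne0.\]
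For (3), the same pairing equals $\langle Pw,\psi'\rangle$, where $w$ is a combination of regular parameters in which $\psi$ has coefficient $\pm\|P\phi_1\|^2$. Then $Pw\ne0$ by Proposition \ref{tensor}. It is not a multiple of $\psi$, since $P\psi\ne\psi$ by Lemma \ref{base}.
\end{proof}

For self-dual sums $m,m'$ of constituents of $\delta$, write $m'\preceq m$ if $m-m'=\beta+\beta^*$ with $\beta$ effective. Equivalently, $m-m'$ is effective with even multiplicity at the self-dual vertices. Call $m$ \emph{full} if it contains $\delta$. The minimal full elements are the $\delta+\sum_{i\in I}\bar\rho_i$, with $I$ a set of odd indices. Each full $m$ lies above exactly one of them.

For a core $c$ let $\bar c$ be the reduction of its parameter, and let $\mathcal C(m)$ be the set of cores with $\bar c\preceq m$. On $\mathcal C(m)$ we consider the equivalence relation generated by identifying the cores of adjacent vectors whose reduction is $\preceq m$.

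\begin{proposition}\label{connected}
If $m$ is full, any two cores in $\mathcal C(m)$ of the same sign are equivalent.
\end{proposition}

We prepare the proof with a construction. For a regular core $c$ let $[a_i]_i$ be its largest summand of index $i$. If there is none, put $a_i=0$ for even $i$ and $a_i=-1$ for odd $i$. We have $a_1+a_2\equiv e$ modulo $2$. Call $c$ \emph{small} if it is regular and $|a_1|+|a_2|\le e$. If a core is not small then $\bar c$ is full, either because it has a singular summand or because its largest arcs cover the circle.

\begin{lemma}\label{small}
Let $m$ be full and let $c\in\mathcal C(m)$ be small. Let $\phi_1$ be obtained from the parameter of $c$ by removing $[a_i]_i$ if $a_i\ge0$ and adding $[1]_i$ if $a_i=-1$. Then $\bar c\preceq\bar\phi_1+\delta\preceq m$. For every discrete $\psi'$ with reduction $\delta$, the core $c$ is equivalent to the core of a vector with parameter $\phi_1\oplus\psi'$.
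\end{lemma}
\begin{proof}
Choose $\psi_a$ with $a\ge|a_1|$ and $e-a\ge|a_2|$. By (E2), some vector $v$ with parameter $\phi_1\oplus\psi_a$ has core $c$. Namely, if $a_i>0$, give the new summand of index $i$ the sign of the removed one. If $a_i=0$, give it the sign $+$. If $a_i=-1$, give the two summands of index $i$ the same sign. In particular $\bar c\preceq\bar\phi_1+\delta$.

The two largest arcs of $c$ are disjoint, and on them $\bar\phi_1+\delta$ agrees with $\bar c$. Elsewhere its multiplicity is $1$, except that it is $2$ at $\bar\rho_i$ when $a_i=-1$. At such a vertex the multiplicity of $m$ is even and positive. Hence $\bar\phi_1+\delta\preceq m$.

The summands of $\psi_a$ are the largest of their indices in $\phi_1\oplus\psi_a$. So $\psi_a$ is the only discrete subparameter with reduction $\delta$, and Lemma \ref{exchange}(2) applies to $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{connected}]
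\emph{Step 1: reduction to minimal $m$.} Suppose that $m$ is not minimal. Call a core \emph{low} if it lies in $\mathcal C(m')$ for some full $m'\prec m$. By induction it suffices to show that every $c\in\mathcal C(m)$ is equivalent to a low core.

First let $c$ be small, with $\phi_1$ as in Lemma \ref{small}. If $\bar\phi_1+\delta\ne m$, then $c$ is low. Otherwise, as $m$ is not minimal, $\phi_1$ has a summand, say $[a]_1$, with $2\le a\le e$. Apply the lemma with $\psi'=\psi_a$. The new parameter contains $[a]_1$ twice, and both copies disappear from its core. Let $\beta,\beta^*$ be the two ends of the arc of $[a]_1$. Then $m-\beta-\beta^*$ is full and the new core lies in $\mathcal C(m-\beta-\beta^*)$. So it is low.

A core that is not small and has $\bar c\ne m$ is low. We have thus dealt with every core such that $\bar c\ne m$. By Lemma \ref{exchange}(1), it remains to treat a regular $c=(\phi,\eta)$ with $\bar c=m$ and $|a_1|+|a_2|\ge e+2$. It is enough to connect $v=v(\phi,\eta)$ to a vector whose parameter has a repeated summand or a gap, where a \emph{gap} means that some $[a+2]_i$ with $a>0$ occurs without $[a]_i$. Indeed, the core of such a vector has reduction different from $m$. Up to exchanging the indices there are two cases.

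\emph{Case $a_2=-1$.} Then $\phi$ contains $\psi=[e+1]_1$, which has reduction $\delta+\bar\rho_2$. If $a_1>e+1$, Lemma \ref{exchange}(3) produces a gap. Suppose that $a_1=e+1$. Then $e\ge3$, since otherwise $m$ is minimal. Only the summand $\psi$ contains $\bar\rho_2$ in its reduction. So Lemma \ref{exchange}(2) applies with
\[\psi'=[e-3]_1\oplus[1]_2\oplus[3]_2.\]
If $e>3$, the summand $[e-3]_1$ is now repeated. If $e=3$, the new parameter is $[2]_1\oplus[1]_2\oplus[3]_2$. Its core either has smaller reduction or falls under the next case.

\emph{Case $a_1,a_2\ge0$.} As $\phi$ has no gaps, it contains some $\psi_a$. Suppose that some $\psi_a\subseteq\phi$ has a nonzero summand that is not the largest of its index in $\phi$. No other parameter with reduction $\delta$ contains that summand, so Lemma \ref{exchange}(3) produces a gap.

Suppose that there is no such $\psi_a$. Since $a_1+a_2>e$, we may assume that $a<a_1$, and then $a=0$, $a_2=e$ and $a_1\ge2$. If $e\ge3$, then $\psi_2$ contradicts our assumption. So $e\le2$, and Lemma \ref{base} covers the reduction of $\psi=[2]_1$. If $a_1>2$, Lemma \ref{exchange}(3) again produces a gap. There remains $\phi=[2]_1\oplus[e]_2$. For $e=1$, Lemma \ref{exchange}(2) with $\psi'=[1]_2\oplus\widetilde\rho$ gives a repeated summand. For $e=2$, both signs of $c$ are $-$, and
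\[\langle Pv,[2]_2\otimes[2]_2\rangle=-2\,\langle P[2]_1,[2]_2\rangle\,\|P[2]_2\|^2\ne0.\]
This also gives a repeated summand.

\emph{Step 2: minimal $m$.} Every $c\in\mathcal C(m)$ is equivalent to the core of a vector with discrete parameter and reduction $m$. This is clear if $\bar c$ is full, and otherwise it follows from Lemma \ref{small} with $\psi'=\widetilde\rho$.

If $m=\delta$ or $m=\delta+\bar\rho_i$, there is an irreducible parameter with reduction $m$, namely $\widetilde\rho$ or $[e+1]_{3-i}$. It carries one basic vector of each sign. We conclude by Lemma \ref{exchange}(2) with $\phi_1=\emptyset$.

Finally let $m=\delta+\bar\rho_1+\bar\rho_2$, so that both indices are odd. We may assume that the discrete parameter contains $[1]_1$ or $[1]_2$. Indeed, by Lemma \ref{exchange}(1) we can take $c$ regular. If $\bar c$ is full, then $c$ contains such a summand because it has no gaps. If not, Lemma \ref{small} leads to $[1]_1\oplus[1]_2\oplus\widetilde\rho$.

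Now Lemma \ref{exchange}(2), with $\phi_1=[1]_i$, connects any such vector to one with parameter $[1]_1\oplus[1]_2\oplus\widetilde\rho$. It connects the latter to vectors with each of the parameters
\[\phi^{(1)}=[1]_1\oplus[e+1]_1,\qquad\phi^{(2)}=[1]_2\oplus[e+1]_2.\]
The two vectors of sign $+$ with parameter $\phi^{(1)}$ both have empty core, which settles that sign.

For the other sign, let $\iota$ multiply $\phi_1\otimes\phi_2$ by $(-1)^j$, where $j$ is the multiplicity of $\bar\rho_1$ in $\bar\phi_2$. This isometry commutes with $P$ and permutes the basic vectors up to sign, so it preserves adjacency. Both summands of $\phi^{(1)}$ contain $\bar\rho_1$ once in their reduction, so $\iota$ exchanges the two vectors of sign $-$ with this parameter. The summands of $\phi^{(2)}$ contain $\bar\rho_1$ zero and two times, so $\iota$ fixes all vectors with that parameter. One of the two vectors is connected to a vector fixed by $\iota$. Applying $\iota$, the other is connected to the same vector.
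\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{nec} it remains to show that $\pi\approx\pi'$ implies linkage. We change the core one cycle at a time. Let $\delta$ be contained in $\bar\lambda(\pi)$, and let $m$ be the part of $\bar\lambda(\pi)$ on $\delta$. Write the core of $\pi$ as $c\oplus c_0$, where $c$ is the part on $\delta$.

Let $v,v'$ be adjacent vectors on $\delta$ with reduction $\preceq m$ and with cores $c,c'$. By \eqref{factor}, the vectors $v\otimes v(c_0)$ and $v'\otimes v(c_0)$ are adjacent. They have sign $\epsilon(G)$, and they belong to a group in the Witt tower of $G$ of dimension at most $n$. By Lemma \ref{dictionary} the corresponding representations are linked. Induce both to $G$ with the same integral general linear part, chosen so that the reduced parameter becomes $\bar\lambda(\pi)$. With Lemma \ref{samecore}, this links $\pi$ to a representation with the same $\bar\lambda$ and with core $c'\oplus c_0$.

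By Proposition \ref{connected}, finitely many such steps lead to the core of $\pi'$. Lemma \ref{samecore} completes the proof.
\end{proof}

\section{Blocks and Linear Primes}\label{last}

\begin{proof}[Proof of Theorem \ref{blocks}]
By Lemma \ref{frob}, the idempotent of a union of Bernstein components is integral if and only if the union is closed under linkage. The conditions of the theorem define an equivalence relation that depends only on the components. So for necessity it suffices to check them when $\pi$ and $\pi'$ are linked.

In view of Theorem \ref{main}, we only have to show that a cycle $\delta$ not contained in $\bar\lambda(\pi)$ is attained on both components or on neither. The two cores have the same part $c$ on $\delta$. By Lemma \ref{cycles}(3), the two reduced general linear parts then have the same number $k$ of constituents that are unramified twists of $\bar\rho_1$. The cycle is attained if and only if $\bar c+\beta+\beta^*$ is full for some sum $\beta$ of $k$ constituents of $\delta$. This is clear if the relevant general linear factors have irreducible reduction. If one does not, it reduces to a whole $\nu$-orbit, and both conditions hold.

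Conversely, assume (1) and (2). Distinct cycles involve distinct classes of unramified twists. So we may move $\pi$ and $\pi'$ in their components until their reduced parameters contain all attained cycles. For each such cycle, the minimal full element $m_0$ below the reduced parameter is the same for both, by the parity condition. By Step 1 above, $\mathcal C(m_0)$ contains a core of the common sign. Using Theorem \ref{main}, we may replace both cores on this cycle by that one. We may thus assume that $\pi$ and $\pi'$ have the same core. By Lemma \ref{samecore} we may also assume that all their general linear factors have irreducible reduction. By (1), these reductions agree up to order, duality and unramified twists. After twisting within the components, Lemma \ref{samecore} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
For $z\in\ZZ_{\mathbb C}(G)$ and a core $c$, let $z_c\in\ZZ_{\mathbb C}(\GL_{k(c)}(E))$ be the function of the general linear part obtained by fixing the core. The map $z\mapsto(z_c)_c$ is a bijection onto the families of regular functions that depend only on $\beta\oplus\beta^*$. By \cite{HM}, it remains to show that $z$ is integral if and only if all $z_c$ are. If $z$ is integral then so are the $z_c$, by Section \ref{prelim}.

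For the converse we use induction on $n$. Let $M=\GL_j(E)\times G'$ be a maximal proper Levi subgroup. The distribution $z_M$ is integral if, for each $\OO$-valued test function $f$ on $\GL_j(E)$, its partial evaluation $z'\in\ZZ_{\mathbb C}(G')$ on $f$ is integral. Now $z'_c$ is the partial evaluation on $f$ of the pullback of $z_c$ to $\GL_j(E)\times\GL_{k(c)-j}(E)$. It is therefore integral, and so is $z'$ by induction. Thus $z_M$ is integral for all proper $M$.

By Lemma \ref{cycles} there are no cycles. Proposition \ref{tensor} and (E4) then show that $P$ is the identity on $\Ell(G)$. By Proposition \ref{integral}, all formal degrees lie in $\OO$. The values of $z$ on elliptic tempered representations lie in $\OO$ as well. Hence $z$ is integral by Proposition \ref{criterion}.
\end{proof}

\end{document}
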